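\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\title{Purely singular continuous spectrum for Schr\"odinger operators with Coulomb decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\negl}{O(m^{-\infty})}

\begin{document}

\begin{abstract}
We prove that in dimension $d\geq5$ a generic smooth potential with $|V(x)|\leq A(1+|x|)^{-1}$ gives $-\Delta+V$ purely singular continuous spectrum on $(0,c_dA^2)$. If $A$ is replaced by any function tending to infinity, the same holds on all of $(0,\infty)$.
\end{abstract}
\maketitle

\section{Introduction and main results}

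Let $V$ be a real function on $\R^d$ and let $H=-\Delta+V$ act on $L^2(\R^d)$. Our subject is the positive spectrum of $H$ when nothing is known about $V$ except a bound
\begin{equation}\label{decay}
|V(x)|\leq \frac{A}{(1+|x|)^{\sigma}}.
\end{equation}

In one dimension the picture is well understood. The absolutely continuous spectrum fills $[0,\infty)$ if $\sigma>\frac12$ \cite{CK,Rem}, and even if $V\in L^2$ \cite{DK}. At the Coulomb rate $\sigma=1$ there is no singular continuous spectrum, however large $A$ is. This is due to Kiselev \cite{Kis}, and to Liu \cite{Liu} for discrete operators. Kiselev also showed that an embedded singular continuous component can appear once $A$ is replaced by a function tending to infinity.

In higher dimensions the positive spectrum is purely absolutely continuous if $\sigma>1$ \cite{Agmon,Kato}. For $\sigma\leq1$, results on the absolutely continuous spectrum have needed smoothness, oscillation or randomness of $V$; see the survey \cite{DenKis}. Simon \cite{Sim21} conjectured that it is preserved whenever $\int|x|^{1-d}V^2\,dx<\infty$, and hence whenever $\sigma>\frac12$. Becker and Yang \cite{BY} recently disproved this for all $d\geq2$. Their potentials are bounded, satisfy $\int|x|^{1-d+s}V^2\,dx<\infty$ with any given $s<\frac13$, and have pure point spectrum. Their theorem asserts no pointwise decay.

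We show that in high dimensions the absolutely continuous spectrum can disappear already at $\sigma=1$, with no logarithmic or other unbounded correction. For a bounded function $\Gamma\geq0$ tending to zero at infinity, let $X_\Gamma$ be the set of real $V\in C^\infty(\R^d)$ with $|V|\leq\Gamma$. With locally uniform convergence of all derivatives, $X_\Gamma$ is completely metrizable.

\begin{theorem}\label{main}
Let $d\geq5$. There is $c_d>0$ with the following property. Suppose that $A=\liminf_{|x|\to\infty}|x|\Gamma(x)\in(0,\infty]$. Then for every $V$ in a dense $G_\delta$ subset of $X_\Gamma$, the spectrum of $-\Delta+V$ on $(0,c_dA^2)$ is purely singular continuous.
\end{theorem}

By Weyl's theorem the spectrum contains the whole interval. Two choices of $\Gamma$ give the following.

\begin{corollary}
Let $d\geq5$.
\begin{enumerate}[(i)]
\item For every $E>0$ there is a smooth $V(x)=O(|x|^{-1})$ such that $-\Delta+V$ has purely singular continuous spectrum on $(0,E)$.
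\item For every positive function $h(r)\to\infty$ there is a smooth $V$ with $|V(x)|\leq h(|x|)(1+|x|)^{-1}$ such that $-\Delta+V$ has purely singular continuous spectrum on $(0,\infty)$.
\end{enumerate}
\end{corollary}

Thus both one-dimensional facts about Coulomb decay fail, and they fail on a full interval. The dependence on $A^2$ is the one dictated by scaling. We make no attempt to estimate $c_d$, and our proof does not cover $d=2,3,4$.

Here is an informal description of the proof. A potential of size $1/r$ on a shell of radius $r$ reflects a wave only in an energy window of length about $1/r$. These lengths are summable over dyadic shells. We therefore first send different energies in different directions, and then reflect each energy separately. The sorting must gain more than one binary digit of the energy per dyadic shell. With $A$ fixed, each measurement of a digit has a fixed chance of error, while the number of measurements is unbounded. So the errors have to be corrected. Our potential carries out an adaptive search with retries, and the direction of the wave records the outcomes obtained so far.

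Several ideas are borrowed. Repeated partial reflection as a source of singular spectrum goes back to Pearson \cite{Pea}, and the category argument to Simon \cite{Sim95}. Concentrating a wave by a lens before reflecting it appears in \cite{BY}. Our elementary operation is Bragg coupling of two waves \cite{Kog}. The error correction is modelled on noisy binary search \cite{Hor,FRPU}.

\section{Preliminaries}

From now on $H=-\frac12\Delta+V$, which affects only the value of $c_d$. Potentials are real. The spectral measure of $\psi$ is $\mu^H_\psi$. For a measure $\mu$, we write $\mu'$ for the density of its absolutely continuous part and $\|\mu\|$ for its total variation. Constants depend only on $d$ unless we say otherwise, and $D=-i\partial$.

\begin{lemma}\cite{RS}\label{scat}
If $V\in C_c^\infty$, the spectrum of $H$ on $(0,\infty)$ is purely absolutely continuous. If $\mu^H_\psi$ is supported in a compact set $I\subset(0,\infty)$, there is $\psi_+$ with $\|\psi_+\|=\|\psi\|$ and $\operatorname{supp}\hat\psi_+\subset\{|\xi|^2/2\in I\}$ such that $e^{-i\tau H}\psi-e^{i\tau\Delta/2}\psi_+\to0$ as $\tau\to\infty$. Moreover, for every $\varphi\in L^2$,
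\begin{equation}\label{free}
e^{i\tau\Delta/2}\varphi-(i\tau)^{-d/2}e^{i|x|^2/2\tau}\hat\varphi(x/\tau)\to0\quad\text{in }L^2.
\end{equation}
\end{lemma}

\begin{lemma}\cite{Sim95}\label{wonder}
Consider a complete metric space of self-adjoint operators in which convergence implies strong resolvent convergence. The operators with no eigenvalue in a given closed set form a $G_\delta$.
\end{lemma}

Put $p=d-2\geq3$. We use the coordinates $x=r(\sin\phi,\cos\phi\cdot\mathbf s(\theta))$, where $\mathbf s:\R^p\to S^p$ is inverse stereographic projection, in the region $|\phi|<1$, $\theta\in[0,1]^p$. Functions are multiplied by the square root of the Jacobian, so that the measure becomes $dr\,d\phi\,d\theta$. Then
\begin{equation}\label{lap}
-\tfrac12\Delta=\tfrac12D_r^2+\frac1{2r^2}\left(D_\phi^2+\gamma|D_\theta|^2+\gamma_1\cdot D_\theta+\gamma_0\right),
\end{equation}
where $\gamma>0$, $\gamma_1$, $\gamma_0$ are smooth functions of $(\phi,\theta)$. The phase of an outgoing wave with wave number $k$ and angular momentum $\ell$ is
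\[
\Phi_{k,\ell}=\ell\phi+kr+\int_r^\infty\left(k-\sqrt{k^2-\ell^2/t^2}\right)dt.
\]
Fix smooth cutoffs with values in $[0,1]$: $\zeta_0\in C_c^\infty(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$, and $\zeta_1\in C_c^\infty(0.8,1.2)$, equal to $1$ on $[0.9,1.1]$. Put $\zeta_{k,\tau}=\zeta_0(\phi)\zeta_1(r/k\tau)$.

A \emph{scale} is a pair $(T,\eps)$ with $\eps$ small and $T\geq1/\eps$. We associate with it
\[
m=\exp\big((\log\eps^{-1})^{3/4}\big)
\]
and the power of two $\lambda\in[mT^{-1/2},2mT^{-1/2})$. Note that $\eps=\negl$, that is, $\eps\leq C_nm^{-n}$ for every $n$. Given $0<N\leq T/4$, put
\[
q=\sqrt{NT},\qquad\alpha=\sqrt{N/T}.
\]
A \emph{packet} of \emph{resolution} $N$ at this scale is a function
\[
\zeta_{k,T}\,e^{i\Phi_{k,\ell}}\,a(r,\phi)\,\lambda^{-p/2}1_Q(\theta).
\]
Here $Q\subset[0,1]^p$ is a dyadic cube of side $\lambda$, $|k-1|\leq0.1$, $|\ell|\leq q$, and $a\in L^2(\R^2)$ satisfies
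\begin{equation}\label{packet}
\operatorname{supp}\hat a\subset\{|\xi_r|\leq1/N,\ |\xi_\phi|\leq1/\alpha\},\qquad\|(r-kT)a\|\leq\eps T\|a\|.
\end{equation}
We call $\|a\|^2$ the \emph{mass} of the packet. It is an upper bound for its squared norm.

\begin{lemma}\label{round}
Fix $T,\eps,N,k,\ell$ as above. Let $O$ be a union of dyadic cubes of side $\lambda$, let $b\in L^2(\R^2\times O)$, and put
\[
[b]=N\|D_rb\|+\alpha\|D_\phi b\|+\lambda\|D_\theta b\|+\frac{\|(r-kT)b\|+N\|b\|}{\eps T}.
\]
Then $\zeta_{k,T}e^{i\Phi_{k,\ell}}b$ is within $C[b]$ of a sum of packets with these parameters, in distinct cubes of $O$, whose total mass is at most $\|b\|^2$.
\end{lemma}

\begin{proof}
Average $b$ in $\theta$ over each cube. By the Poincar\'e inequality this costs $C\lambda\|D_\theta b\|$, and it does not increase the other terms of $[b]$. Next apply $\zeta_0(ND_r)\zeta_0(\alpha D_\phi)$. This costs $2N\|D_rb\|+2\alpha\|D_\phi b\|$, and it increases $\|(r-kT)b\|$ by at most $CN\|b\|$. Finally discard the cubes in which the second condition of \eqref{packet} fails. Their total mass is at most $C[b]^2$.
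\end{proof}

\section{Technical Lemmas}

The first lemma says that a wave which is sorted by energy can be partly reflected.

\begin{lemma}\label{reflect}
Let $V$ be bounded, let $\psi$ be a real unit vector, and let $T>0$, $K\geq1$. Suppose that finitely many $\psi_j\in H^2(\R^d)$, with disjoint supports $\Omega_j$, and real numbers $E_j$ satisfy
\[
\sum\|\psi_j\|^2\leq1,\qquad\sum\|(H-E_j)\psi_j\|^2\leq\frac{K^2}{T^2},\qquad\Big|\Big\langle\sum\psi_j,e^{-iTH}\psi\Big\rangle\Big|\geq\frac1K.
\]
Then there is a potential $W$ supported in $\Omega=\bigcup\Omega_j$, with $|W|\leq1/T$, such that $\|\mu_\psi^{H+W}-\mu_\psi^H\|\geq c(K)>0$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $K$. Put $\psi(\tau)=e^{-i\tau H}\psi$ and
\[
u(E)=(H-E-i/T)^{-1}\psi=i\int_0^\infty e^{iE\tau-\tau/T}\psi(\tau)\,d\tau.
\]
Since the supports are disjoint, the derivative of $\sum_je^{iE_j(\tau-T)}\langle\psi_j,\psi(\tau)\rangle$ is at most $K/T$ in modulus. Take a smooth $\chi\geq0$ of integral one, supported in $|s-1|\leq1/(2K^2)$. Define $\Psi$ on $\Omega_j$ by
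\[
\Psi=T^{-1}\int\chi(\tau/T)e^{iE_j(\tau-T)}\psi(\tau)\,d\tau.
\]
Then $\|\Psi\|_{L^2(\Omega)}\geq1/(2K)$. Let $\mathsf k$ be the Schwartz function with $\int\mathsf k(t)e^{its}dt=-ie^s\chi(s)$. Since $\int\mathsf k=0$, on $\Omega_j$ we have
\begin{equation}\label{osc}
|\Psi|=T^{-1}\Big|\int\mathsf k(t)\big(u(E_j+t/T)-u(E_j)\big)dt\Big|.
\end{equation}

If $v$ is a $C^1$ function on an interval and $\int|(v^2)'|\leq\rho$, then any two values of $v$ differ by at most $4\sqrt\rho$. Indeed, either $|v|^2\leq3\rho$ everywhere, or $|v|^2\geq\rho$ everywhere, and in the second case $\int|v'|\leq\sqrt\rho$. Applying this in \eqref{osc} at almost every $x$, we get
\[
|\Psi|^2\leq CT^{-2}\int_0^{1/T}\sup_{n\in\Z}|(u^2)'(E+n/T)|\,dE.
\]
Hence there is $E$ such that the functions $G_n=(u^2)'(E+n/T)$ satisfy $\int_\Omega\sup_n|G_n|\,dx\geq cT^3$. Choose finitely many disjoint sets $\Omega^n\subset\Omega$ with $\sum_n\int_{\Omega^n}|G_n|\geq cT^3$. Let $W_n$ be the sign of the real or of the imaginary part of $G_n$ on $\Omega^n$, and zero elsewhere, so that $|\int W_nG_n|\geq\frac12\int_{\Omega^n}|G_n|$. Put $W=\delta T^{-1}\sum\pm W_n$ with $0<\delta\leq1$. Averaging over the signs shows that, for some choice of them,
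\begin{equation}\label{signs}
\sum_n\Big|\int WG_n\Big|\geq c\delta T^2.
\end{equation}

Let $\nu=\mu_\psi^{H+W}-\mu_\psi^H$ and $z=E+i/T$. As $H$ and $\psi$ are real, the resolvent identity gives
\[
\int\frac{d\nu(t)}{t-z}=-\int Wu^2\,dx+\int Wu\cdot(H+W-z)^{-1}Wu\,dx.
\]
Differentiate in $E$. The derivative of the last term is at most $3\delta^2\|u\|^2$. Now sum the moduli over the points $z+n/T$, using $\sum_n|t-z-n/T|^{-2}\leq CT^2$ both for $\nu$ and for $\|u\|^2$. By \eqref{signs}, $C\|\nu\|\geq c\delta-C\delta^2$. It remains to fix a small $\delta$.
\end{proof}

We next reduce the motion of one packet to a system in which any two components can be coupled at will. Fix a packet of mass one with
\begin{equation}\label{range}
\eps^{-2}\leq N\leq\eps^2T.
\end{equation}
Then $\alpha$, $1/N$ and $\lambda$ are all $\negl$. Put $T'=m^{4.1}T$ and $s=\tau/T\in[1,m^{4.1}]$. Let $\theta_Q$ be the center of $Q$ and $\vt=(\theta-\theta_Q)/\lambda\in Q_0=(-\frac12,\frac12)^p$. We identify $L^2(d\theta)$ with $L^2(d\vt)$ unitarily. Define
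\begin{gather*}
U_1=\frac{\alpha D_\phi}{k^2},\qquad U_2=-\frac{ND_r}{2k^3},\qquad\hbar(\phi)=\frac{\gamma(\phi,\theta_Q)}{k^2T\lambda^2},\\
\mathcal T_\tau=\exp\big(-i(\tau-T)(kD_r+\tfrac12D_r^2)\big).
\end{gather*}
We extend $\hbar$ from $|\phi|\leq1$ to $\R$ so that $m^2\hbar$ is bounded above and below and has bounded derivatives.

Consider at most $m^C$ \emph{beams} $j=0,1,2,\dots$, with \emph{levels} $\nu_j\in\nu_0+\Z$, where $\nu_0=\ell/q$ and $|\nu_j|\leq m^C$. Let $\kappa_{ij}(s,\phi,\vt)=\overline{\kappa_{ji}}$ be smooth couplings, with $\kappa_{jj}=0$. Assume that they are supported in $3\leq s\leq m^2$, $\vt\in Q_0$, and that their derivatives of order at most two are bounded by $m^C$. Suppose that functions $b_j(s;r,\phi,\vt)$, compactly supported in $\vt\in Q_0$ and Lipschitz in $s$, solve
\begin{equation}\label{system}
i\partial_sb_j=\frac1{s^2}\Big(\frac\hbar2|D_\vt|^2+\nu_jU_1+\nu_j^2U_2\Big)b_j+\sum_i\kappa_{ji}b_i+e_j.
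\end{equation}
We assume that the $b_j$ are \emph{tame}: for every product $Z$ of at most three of the operators $ND_r$, $\alpha D_\phi$, $D_{\vt_i}$,
\[
\|Zb_j\|+\|Z\partial_sb_j\|+(\eps T)^{-1}\|(r-kT)Zb_j\|\leq m^C.
\]
Give the beams the distinct angular momenta $\ell_j=q(\nu_j+j\sqrt\eps)$, write $\Phi_j=\Phi_{k,\ell_j}$, and put
\begin{align}
V&=T^{-1}1_{|\phi|<1}\sum_{i,j}\kappa_{ij}(r/kT,\phi,\vt)\,e^{i(\Phi_i-\Phi_j)},\label{pot}\\
\Psi^0(\tau)&=e^{-ik^2(\tau-T)/2}\,\zeta_{k,\tau}\sum_je^{i\Phi_j}\,\mathcal T_\tau b_j(\tau/T).\label{ansatz}
\end{align}

\begin{lemma}\label{reduce}
There is a function $\Psi(\tau)$, $T\leq\tau\leq T'$, supported in $\{\theta\in Q\}\cap\operatorname{supp}\zeta_{k,\tau}$ and equal to $\Psi^0$ at $\tau=T,T'$, such that
\[
T\|(i\partial_\tau-H)\Psi\|\leq\sum_j\|e_j(s)\|+\negl.
\]
\end{lemma}

\begin{proof}
For a phase $\Xi=L\phi+\sigma(r)$, put $\mathcal E=\frac12(\sigma'^2+L^2/r^2-k^2)$. By \eqref{lap},
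\begin{multline}\label{conj}
e^{-i\Xi}\big(-\tfrac12\Delta-\tfrac12k^2\big)e^{i\Xi}=\mathcal E+\big(kD_r+\tfrac12D_r^2\big)+(\sigma'-k)D_r+\frac L{r^2}D_\phi+\frac{\gamma|D_\theta|^2}{2r^2}\\
-\tfrac i2\sigma''+\frac{D_\phi^2+\gamma_1\cdot D_\theta+\gamma_0}{2r^2}.
\end{multline}
We also have
\begin{equation}\label{position}
(r-k\tau)\mathcal T_\tau=\mathcal T_\tau\big(r-kT+(\tau-T)D_r\big).
\end{equation}
Hence $\|(r/kT-s)\mathcal T_\tau Zb_j\|=\negl$ when $Z$ has at most two factors. So in every coefficient with derivative $O(m^C)$ we may replace $r/kT$ by $s$.

Take $\Xi=\Phi_j$. Then $\mathcal E=0$, and $kD_r+\frac12D_r^2$ is cancelled by the derivative of $\mathcal T_\tau$. Multiply \eqref{conj} by $T$. The last three terms on its first line become $s^{-2}\nu_j^2U_2$, $s^{-2}\nu_jU_1$ and $\frac12s^{-2}\hbar|D_\vt|^2$. Apart from the replacement just described, the error is $O(m^C(\alpha^2+\sqrt\eps+\lambda))$. The second line contributes $O(m^C(\alpha^2+N^{-1}+T^{-1/2}))$. The commutators with $\zeta_{k,\tau}$ contribute $O(m^C(\alpha+N^{-1}))$, together with $T(\partial_\tau+k\partial_r)\zeta_{k,\tau}=O(|r/kT-s|)$. All these errors are $\negl$.

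Up to the common prefactor in \eqref{ansatz}, $TV\Psi^0$ is the sum of the terms
\[
\kappa_{ij}\,e^{i\Xi}\,\mathcal T_\tau b_l,\qquad\Xi=\Phi_i-\Phi_j+\Phi_l.
\]
Those with $l=j$ cancel the couplings in \eqref{system}. Suppose that $l\neq j$. The vectors $P_j=(\partial_r\Phi_j,\ell_j/r)$ all have length $k$, so
\[
\mathcal E=(P_i-P_j)\cdot(P_l-P_j)=\frac{(\ell_i-\ell_j)(\ell_l-\ell_j)}{r^2}\Big(1+\frac{(\ell_i+\ell_j)(\ell_l+\ell_j)}{r^2\,\partial_r(\Phi_i+\Phi_j)\,\partial_r(\Phi_l+\Phi_j)}\Big).
\]
Thus $|T\mathcal E|\geq N\eps m^{-C}\geq\eps^{-1}m^{-C}$, and $|r\mathcal E'|+|r^2\mathcal E''|\leq C|\mathcal E|$. Add the corrector $-(T\mathcal E)^{-1}\kappa_{ij}e^{i\Xi}\mathcal T_\tau b_l$ to the sum in \eqref{ansatz}. The term $\mathcal E$ of \eqref{conj} then cancels the unwanted term. The remaining terms, and the product with $TV$, are estimated as before and carry the additional factor $(T\mathcal E)^{-1}=\negl$. The correctors vanish at $\tau=T,T'$ by the support condition on $\kappa_{ij}$.
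\end{proof}

The next two lemmas contain the search. Fix $\omega\in C_c^\infty(0,1)$ with $\omega\geq0$ and $\int\omega=\pi/2$. For a real function $\mathfrak d$ on $[0,1]$, put $\Theta(t)=\int_0^t\mathfrak d$ and solve
\[
ic_0'=\omega e^{-i\Theta}c_1,\qquad ic_1'=\omega e^{i\Theta}c_0,\qquad(c_0,c_1)(0)=(1,0).
\]
Let $\Pi(\mathfrak d)=|c_1(1)|^2$. For an integer $B\geq1$, put $x_b=(b-B/2)/20$, $1\leq b\leq B$.

\begin{lemma}\label{probe}
Let $x\in\R$ and $y\geq0$. Run independent trials $(n,b)$, $n\geq0$, $1\leq b\leq B$, in lexicographic order. Suppose that trial $(n,b)$ succeeds with probability
\[
\Pi\big(\varrho_{n,b}(t)(2^{-n}x-x_b)+y_{n,b}\big),
\]
where the constants $y_{n,b}$ satisfy $|y_{n,b}|\leq2^{-n}y$, and $\frac14\leq\varrho_{n,b}\leq2$, $|\varrho_{n,b}'|,|\varrho_{n,b}''|\leq6$. Then the first successful trial $(n,b)$ satisfies
\[
\E\,4^n+\E\,(x-2^nx_b)^2\leq C(1+x^2/B^2+y^2),
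\]
with $C$ independent of $B$.
\end{lemma}

\begin{proof}
We have $\Pi(0)=1$, and Duhamel's formula gives $\Pi(\mathfrak d)\geq\frac78$ if $|\mathfrak d|\leq\frac3{20}$. Suppose instead that $|\mathfrak d|\geq L/8\geq1$ and $|\mathfrak d'|,|\mathfrak d''|\leq6L$. One integration by parts in $c_1(t)=-i\int_0^t\omega e^{i\Theta}c_0$ gives $c_1(t)=O(1/L)$ and
\[
c_1(1)=\int_0^1e^{i\Theta}(\omega/\mathfrak d)'c_0-i\int_0^1\omega^2c_1/\mathfrak d.
\]
Integrating by parts again in the first integral, we find $\Pi(\mathfrak d)\leq CL^{-4}$.

Let $n_0\geq0$ be the least integer with $2^{-n_0}|x|\leq B/40$ and $2^{-n_0}y\leq1/20$. For each $n\geq n_0$, some trial $(n,b)$ has $|\mathfrak d|\leq\frac3{20}$. So the probability $\pi_n$ of reaching $(n,1)$ is at most $8^{n_0-n}$, and
\[
\E\,4^n\leq\sum_n4^n\pi_n\leq C4^{n_0}\leq C(1+x^2/B^2+y^2).
\]
Put $X=x-2^nx_b$. The outcomes with $|X|\leq8(y+2^n)$ contribute at most $C(y^2+\E\,4^n)$ to $\E X^2$. For the others the second estimate on $\Pi$ applies with $L=|2^{-n}x-x_b|\geq8$. They contribute at most $C\sum_n4^n\pi_n\sum_bL^{-2}\leq C\sum_n4^n\pi_n$.
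\end{proof}

Now consider beams $j\geq1$ with levels $\nu_j$ and \emph{velocities} $v_j\in\R^p$. For a parameter $u=(u_1,u_2)\in[-2,2]^2$, let $\beta_j(s,Y)$, $s\geq4$, $Y\in\R^p$, solve
\begin{equation}\label{transport}
i\partial_s\beta_j=\Big(\frac{\nu_ju_1+\nu_j^2u_2}{s^2}+v_j\cdot D_Y\Big)\beta_j+\sum_ic_{ji}(s)\beta_i,
\end{equation}
where $c_{ij}=\overline{c_{ji}}$, $c_{jj}=0$, and $\beta_1(4)=g$, $\beta_j(4)=0$ for $j>1$.

\begin{lemma}\label{search}
Fix $g\in C_c^\infty(\R^p)$ with $\|g\|\leq1$; constants may depend on $g$. For all large $m$ and all $\nu_0\in[-1,1]$ there are a system \eqref{transport}, a set $\mathcal G$ of beams and points $\hat u^j\in\R^2$, $j\in\mathcal G$, all independent of $u$, with the following properties.
\begin{enumerate}[(i)]
\item $\nu_1=\nu_0$, $v_1=0$, $\nu_j\in\nu_0+\Z$, $|\nu_j|\leq m^{3.2}$ and $|v_j|\leq Cm^{-0.01}$. The $c_{ij}$ are smooth and supported in $[m^{0.01},m^{1.98}]$, and $|c_{ij}|\leq C/s$. Their first two derivatives, the $|\hat u^j|$ and the number of beams are at most $m^C$.
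\item There are smooth cutoffs $\chi_{ij}=\chi_{ji}$ in $(s,Y)$, with bounded derivatives, which equal $1$ within distance $1$ of the supports of $\beta_i(s)$ and $\beta_j(s)$ whenever $c_{ij}(s)\neq0$. At each point $(s,Y)$, at most one pair $\{i,j\}$ has $c_{ij}\chi_{ij}\neq0$.
\item For $s\geq m^{0.01}$, all $\beta_j$ and $c_{ij}\chi_{ij}$ are supported in $|Y|\leq Cm^{-0.01}s$. For $j\in\mathcal G$ and $s\geq m^{1.98}$, $\beta_j$ is supported in $|Y-sv_j|\leq m^{0.01}$. The $v_j$, $j\in\mathcal G$, are $m^{-1.98}$-separated.
\item For $s\geq m^{1.98}$ we have $\sum_{j\notin\mathcal G}\|\beta_j\|^2\leq C/\log m$ and
\[
\sum_{j\in\mathcal G}|u_1-\hat u_1^j|^2\|\beta_j\|^2\leq Cm^{-2},\qquad\sum_{j\in\mathcal G}|u_2-\hat u_2^j|^2\|\beta_j\|^2\leq Cm^{-8.58}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: pulses and probes.} A \emph{pulse} couples a parent beam, of level $\nu$ and velocity $v$, to a new and so far empty child, of level $\nu'$ and velocity $v+\xi$. It lasts for an interval $[t,t+\delta]$. The pulse \emph{tuned to} $(\hat f,\hat\eta)\in\R\times\R^p$ has
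\[
c_{\rm child,parent}(s)=\delta^{-1}\omega\Big(\frac{s-t}\delta\Big)\exp\Big(-i\int_t^s(\hat f\sigma^{-2}+\xi\cdot\hat\eta)\,d\sigma\Big).
\]
Let $\eta$ be the Fourier variable dual to $Y$, and put $f=(\nu'-\nu)u_1+(\nu'^2-\nu^2)u_2$. For each $\eta$, the pulse transfers to the child the fraction $\Pi(\mathfrak d)$ of the parent's squared amplitude, where
\begin{equation}\label{detune}
\mathfrak d=\delta\big((f-\hat f)s^{-2}+\xi\cdot(\eta-\hat\eta)\big)
\end{equation}
is regarded as a function of $(s-t)/\delta$. By finite speed of propagation, in the frame of the parent the union of the two supports grows by at most $|\xi|\delta$.

Suppose that a beam is \emph{activated} at time $s_*$. By this we mean that it is then supported within distance $w\geq1$ of a center moving with its velocity, and that we start to \emph{probe} it. A probe is given by numbers $K\geq2$, $B$ and by $K^{-1}$-separated vectors $\mathbf e_1,\dots,\mathbf e_B$ with $1\leq|\mathbf e_b|\leq2$. For each $n\geq0$, divide $[2^ns_*,2^{n+1}s_*]$ into $B$ equal intervals. On the $b$-th of them apply a pulse with
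\[
\xi=4^{-n}(w/s_*)\,\mathbf e_b.
\]
The sum of $|\xi|\delta$ over all these pulses is at most $4w$. So the parent, and each child during its pulse, stay within $5w$ of the parent's center. The center of the child $(n,b)$ starts from the center of the parent at the end of the pulse. We activate this child at the time
\begin{equation}\label{activate}
s_*'=1000K4^ns_*,
\end{equation}
with radius $5w$. For the pulses of this probe, let the cutoff $\chi_{ij}$ equal $1$ within $8w$ of the parent's center and vanish beyond $9w$.

\emph{Step 2: geometry.} The \emph{territory} of the beam activated above is the set of $(s,Y)$ with $s\geq s_*$ and $Y$ within $20ws/s_*$ of its center. It contains the beam's cutoffs, its children and their territories.

The center of a child differs from that of its parent by $s\xi$, up to an error of at most $4w$. Its vector $\xi$ is at distance at least $4^{-n}w/(Ks_*)=1000w/s_*'$ from $0$ and from the vectors of its siblings. Its territory has radius $100ws/s_*'$. Hence the territories of siblings are disjoint from each other and from the cutoffs of the parent's probe. This proves (ii).

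\emph{Step 3: the protocol.} We will fix first a large integer $B_0$ and then a large fifth power $\Lambda$. Put
\[
M=\Lambda^{8/5},\qquad J=\Big\lfloor\frac{1.96\log m}{\log\Lambda}\Big\rfloor,\qquad S=m^{1.98}.
\]
Activate beam $1$ at $s_0=m^{0.01}$, with a fixed radius $w_0$. Every line of descent goes through cycles $l=0,\dots,J-1$, each made of $p+1$ probes. Cycle $l$ starts at a time $s_l$, which depends on the line, with radius $w_l=5^{(p+1)l}w_0$.

The first probe of cycle $l$ has $K=\Lambda$ and $B=\Lambda^3$, with distinct $\mathbf e_b\in\Lambda^{-1}\Z^p$. This is where $p\geq3$ is used. It raises the level from $\nu_0+M^l-1$ to $\nu_0+M^{l+1}-1$. So the quantity $f$ equals
\begin{equation}\label{fl}
f_l=(M-1)M^l\big(u_1+2(\nu_0-1)u_2\big)+(M^2-1)M^{2l}u_2.
\end{equation}
We use this formula also for $l=-1,-2$. Note that $f_l=(M+M^2)f_{l-1}-M^3f_{l-2}$.

Each beam carries estimates $\hat f_{l-1}$, $\hat f_{l-2}$ and $\hat\eta$, all zero at the start. Put $\tilde f_l=(M+M^2)\hat f_{l-1}-M^3\hat f_{l-2}$. Tune the pulse $(n,b)$ to $(\tilde f_l+2^nx_bBs_l,\hat\eta)$, and let the child take the first entry as its $\hat f_l$. By \eqref{detune}, Lemma \ref{probe} applies with
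\[
x=\frac{f_l-\tilde f_l}{Bs_l},\qquad y=\frac{2w_l|\eta-\hat\eta|}B,\qquad\varrho_{n,b}=(2^ns_l/s)^2.
\]

The other $p$ probes keep the level. The $i$-th has $K=B=B_0$, and $\mathbf e_b$ is $1+b/B_0$ times the $i$-th coordinate vector. Its pulse $(n,b)$ is tuned to $\hat f=0$ and to $\hat\eta$ with $\hat\eta_i$ replaced by $\hat\eta_i+2^nx_bB_0/w$. The child inherits this new estimate. Lemma \ref{probe} applies with
\[
x=w(\eta_i-\hat\eta_i)/B_0,\qquad y=0,\qquad\varrho_{n,b}=1+b/B_0.
\]

We omit all pulses that end after time $S$. Let $\mathcal G$ consist of the beams that have completed $J$ cycles and have $s_J\leq S$. For these, define $\hat u^j$ by solving the two linear equations $f_l=\hat f_l$, $l=J-2,J-1$, for $u$.

A beam is determined by at most $(p+1)J$ pairs $(n,b)$, with $\sum n\leq C\log m$. So there are at most $m^C$ beams. The remaining bounds in (i) follow from the definitions. For $\Lambda$ large we have $Cw_J\leq m^{0.01}$, and the center of beam $j$ is within $Cw_J$ of $sv_j$. The territories of the beams in $\mathcal G$ are disjoint cones of aperture at least $1/S$, and everything lies in the territory of beam $1$. This proves (iii).

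\emph{Step 4: the errors.} Fix $u$, and let $\eta$ be random with density $|\hat g|^2/\|g\|^2$. The transfer fractions define a random line of descent, for the moment without the time limit $S$. For $j\in\mathcal G$, $\|\beta_j\|^2/\|g\|^2$ is the probability that this line reaches $j$. Let $\E_l$ denote expectation conditioned on $\eta$ and on the cycles before $l$. Until the last paragraph of the proof, constants do not depend on $\Lambda$.

Put $s_{-1}=s_0/\Lambda$, $s_{-2}=s_0/\Lambda^2$ and
\[
F_l=\frac{(f_l-\hat f_l)^2}{(\Lambda^3s_l)^2},\qquad G_l=w_l^2|\eta-\hat\eta|^2,\qquad Z_l=1+G_l+F_{l-1}+\tfrac12F_{l-2},
\]
where $\hat\eta$ is taken at the start of cycle $l$. Lemma \ref{probe} gives $\E_lG_{l+1}\leq CB_0^2+CB_0^{-2}G_l$, with $C$ independent of $B_0$. Fix $B_0$ so that $CB_0^{-2}\leq\frac14$. Since $s_{l+1}\geq\Lambda s_l$, the first probe of cycle $l$ has
\[
|x|/B\leq2\Lambda^{-4/5}F_{l-1}^{1/2}+\Lambda^{-1/5}F_{l-2}^{1/2},\qquad y\leq2\Lambda^{-3}G_l^{1/2}.
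\]
Therefore $\E_lF_l\leq C+C\Lambda^{-2/5}Z_l$. For large $\Lambda$ we obtain
\begin{equation}\label{drift}
\E_lZ_{l+1}\leq\tfrac23Z_l+C.
\end{equation}
As $\E Z_0\leq C$ for large $m$, it follows that $\E Z_l\leq C$ for all $l$.

Let $n_l$ be the sum of the indices $n$ over the probes of cycle $l$. By Lemma \ref{probe}, $\E_ln_l^2\leq CZ_l$. By \eqref{drift}, $\E_lZ_{l+1}^{1/2}\leq0.9Z_l^{1/2}+C$. Summing these inequalities gives
\[
\sum_{l<J}n_l\leq C\big(J+Z_0^{1/2}+|\mathcal M|+|\mathcal M'|\big),
\]
where $\mathcal M=\sum_{l<J}(n_l-\E_ln_l)$ and $\mathcal M'=\sum_{l<J}(Z_{l+1}^{1/2}-\E_lZ_{l+1}^{1/2})$. Both are martingale sums with second moment at most $CJ$. So $\sum n_l\leq CJ$ outside an event of probability $C/J$. By \eqref{activate} we then have $s_J\leq s_0(C\Lambda)^J$, and this is at most $S$ once $\Lambda$ is large. We now fix $\Lambda$. Since $\sum\|\beta_j\|^2=\|g\|^2$, the first bound in (iv) follows.

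If $s_J\leq S$, then \eqref{fl} gives $|u_1-\hat u_1|\leq CSM^{-J}Z_J^{1/2}$ and $|u_2-\hat u_2|\leq CSM^{-2J}Z_J^{1/2}$. Since $M^J\geq cm^{3.136}$, the other two bounds follow.
\end{proof}

The last lemma combines these results. It improves the resolution by a larger factor than it increases the radius.

\begin{lemma}\label{step}
There is a constant $A_1$ such that the following holds for all small $\eps$. Let $\psi$ be a packet at scale $(T,\eps)$, in the cube $Q$, with mass $\|a\|^2$, with $|k-1|\leq0.05$ and with resolution $N$ satisfying \eqref{range}. Let
\[
T'=m^{4.1}T,\qquad m^{-2}\leq\eps'/\eps\leq m^2,\qquad m^{4.2}\leq N'/N\leq m^{4.25}.
\]
Then there exist a potential $V$ with $|V|\leq A_1/r$, supported in $\{\theta\in Q,\ 2T\leq r\leq T'/2\}$, a function $\Psi(\tau)$ supported in $\{\theta\in Q,\ 0.7\tau\leq r\leq1.4\tau\}$, and a sum $\psi'$ of packets at scale $(T',\eps')$ in distinct subcubes of $Q$, such that
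\begin{gather*}
\|\Psi(T)-\psi\|+\|\Psi(T')-\psi'\|\leq C(\log m)^{-1/2}\|a\|,\\
\|(i\partial_\tau-H)\Psi\|\leq Cm^{-1}\tau^{-1}\|a\|\qquad(T\leq\tau\leq T').
\end{gather*}
The new packets have $|k'-k|\leq\eps$, and their total mass is at most $\|a\|^2$. Each has resolution $N'$ or $N/m$. Those of resolution $N/m$ have total mass at most $10^{-4}\|a\|^2$.
\end{lemma}

\begin{proof}
Assume that $\|a\|=1$. We construct a tame solution of \eqref{system}.

\emph{Step 1: a lens.} Let $\chi_m\in C_c^\infty(Q_0)$ take values in $[0,1]$ and equal $1$ at distance more than $m^{-1/4}$ from the boundary, with $n$-th derivatives $O(m^{n/4})$. Then $\|1-\chi_m\|\leq Cm^{-1/8}$. Fix $\chi_0\in C_c^\infty(Q_0)$, with values in $[0,1]$, equal to $1$ off a set of measure $10^{-5}$. Put $\kappa=\delta^{-1}\omega((s-3)/\delta)\chi_0(\vt)$, and solve
\[
i\partial_sg_0=\kappa g_1,\qquad i\partial_sg_1=-\frac{\vt\cdot D_\vt+D_\vt\cdot\vt}{2s}\,g_1+\kappa g_0,\qquad(g_0,g_1)(1)=(\chi_m,0).
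\]
The characteristics of $g_1$ move toward the origin. So $g_1$ and $g_0-\chi_m$ are smooth, independent of $m$ for large $m$, and supported in a fixed compact subset of $Q_0$. As $\delta\to0$, $g_0(4)$ tends to $\cos(\pi\chi_0/2)\chi_m$ in $L^2$. Fix $\delta<\frac12$ so that $\|g_0(4)\|^2\leq10^{-4}$. For $s\geq4$, $g_0$ is constant in $s$ and $g_1=s^{p/2}g(s\vt)$, where $g\in C_c^\infty((-\frac74,\frac74)^p)$ is fixed and $\|g_0\|^2+\|g\|^2\leq1$.

Put $a_s=\exp(-i(1-s^{-1})(\nu_0U_1+\nu_0^2U_2))a$, $\nu_1=\nu_0$, and
\[
b_0=a_sg_0\quad(s\geq1),\qquad b_1=e^{-is|\vt|^2/2\hbar}a_sg_1\quad(s\leq4),\qquad\kappa_{10}=\kappa\,e^{-is|\vt|^2/2\hbar}.
\]
Substitution in \eqref{system} leaves only the terms $\frac12s^{-2}\hbar|D_\vt|^2g_j$ and the commutator of $U_1$ with a function of $\hbar(\phi)$. The commutator is $O(\alpha m^C)$. So these residuals are $O(m^{-1}s^{-2})$.

\emph{Step 2: the search.} Apply Lemma \ref{search} to $g$. On the Fourier support of $a$, the pair $(U_1,U_2)$ takes values in $[-2,2]^2$. Substitute it for $u$ in $\beta_j$, apply the resulting Fourier multiplier to $a_4$, and call the result $\beta_j$ again. For $s\geq4$ and $j\geq1$, put
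\begin{gather*}
\Theta_j=v_j\cdot Y-\tfrac12s|v_j|^2,\qquad\mathcal F_s=\exp\big(-\tfrac i2(s-4)\hbar|D_Y|^2\big),\\
b_j=s^{p/2}e^{-is|\vt|^2/2\hbar}\big[e^{i\Theta_j/\hbar}\mathcal F_s\beta_j\big]_{Y=s\vt},\qquad\kappa_{ij}=\big[c_{ij}\chi_{ij}e^{i(\Theta_i-\Theta_j)/\hbar}\big]_{Y=s\vt}.
\end{gather*}
For $j>1$ let $b_j=0$ when $s\leq4$. The substitution $Y=s\vt$, with the prefactor above, converts $i\partial_s-\frac\hbar2|D_Y|^2$ into $i\partial_s-\frac\hbar{2s^2}|D_\vt|^2$. The factor $e^{i\Theta_j/\hbar}$ is a Galilean transformation. Hence \eqref{transport} gives \eqref{system} exactly, except for the cutoffs $\chi_{ij}$ and for commutators of $U_1$ with functions of $\hbar$. The latter are again $O(\alpha m^C)$.

The system \eqref{transport} is unitary and commutes with $D_Y$, so $\sum_j\|D_Y^n\beta_j\|^2\leq C_n$. Frequencies above $m^{0.001}$ therefore contribute $\negl$. On lower frequencies $\mathcal F_s$ propagates with speed $O(m^{-1.999})$. By nonstationary phase, for every fixed $c>0$,
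\begin{equation}\label{tails}
\mathcal F_s\beta_j=\negl\quad\text{at distance more than }c+m^{-1.995}s\text{ from }\operatorname{supp}\beta_j,
\end{equation}
in $L^2$ and with derivatives. Thus the cutoffs $\chi_{ij}$ cause errors $\negl$. For the same reason we may multiply $b_j$, $j\geq1$, by a fixed function in $C_c^\infty(Q_0)$ that equals $1$ on a large enough subcube.

The $b_j$ are tame. Indeed, $r$ commutes with all the factors applied to $a$ except the multipliers in $U_2$, and their derivatives in $u$ are $O(m^C)$ by Duhamel's formula. More precisely,
\begin{equation}\label{zbound}
\sum_j\|(r-kT)b_j\|^2\leq C\eps^2T^2+m^CN^2\leq C\eps^2T^2.
\end{equation}
Lemma \ref{reduce} now gives $V$, $\Psi$ and the bound on $(i\partial_\tau-H)\Psi$. The bound $|V|\leq A_1/r$ follows from \eqref{pot} and Lemma \ref{search}(i),(ii). Also $\|\Psi(T)-\psi\|\leq Cm^{-1/8}$.

\emph{Step 3: the new packets.} Let $\tau=T'$, and mark the quantities of the new scale with primes. Then $\lambda'/\lambda=m^{-2.05+o(1)}$.

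Since $|\ell_i-\ell_j|\geq q\sqrt\eps$ and $\|D_\phi b_j\|\leq m^C/\alpha$, an integration by parts in $\phi$ shows that distinct terms of \eqref{ansatz} have inner product $O(m^C/(N\sqrt\eps))=\negl$. So by Lemma \ref{search}(iv), discarding all beams $j\geq1$ outside $\mathcal G$ costs $C(\log m)^{-1/2}$.

For $j\in\mathcal G$, let $O_j$ be the union of the cubes of side $\lambda'$ that meet $\{|\vt-v_j|\leq2m^{-1.995}\}$. By Lemma \ref{search}(i),(iii), the $O_j$ are disjoint and lie in $\{|\vt|\leq Cm^{-0.01}\}$. By \eqref{tails}, $b_j=\negl$ outside $O_j$. Define
\[
k'=k-2k^3\hat u_2^j/N,\qquad\ell'=\ell_j+k^2\hat u_1^j/\alpha,\qquad b_j'=\zeta_1(r/kT')\,e^{i(\Phi_j-\Phi_{k',\ell'})}\mathcal T_{T'}b_j.
\]
Then $|k'-k|\leq\eps$ and $|\ell'|\leq2m^{3.2}q\leq q'$. Up to a constant phase and $\negl$, the $j$-th term of \eqref{ansatz} is $\zeta_{k',T'}e^{i\Phi_{k',\ell'}}b_j'$. We estimate the terms of $[b_j']$ in Lemma \ref{round}, with resolution $N'$.

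First, $\partial_r(\Phi_j-\Phi_{k',\ell'})=k-k'+O(m^C/T)$. Hence
\begin{align*}
N'\|D_rb_j'\|&\leq Cm^{4.25}\|(U_2-\hat u_2^j)\beta_j\|+\negl,\\
\alpha'\|D_\phi b_j'\|&\leq Cm^{0.075}\|(U_1-\hat u_1^j)\beta_j\|+\negl.
\end{align*}
By Lemma \ref{search}(iv), the squares of these terms sum to $O(m^{-0.08})$. Next, applying $D_\vt$ to $b_j$ amounts to applying $4D_Y-(Y-sv_j)/\hbar$ to $\beta_j$. So $\sum_j\|D_\vt b_j\|^2\leq Cm^{4.02}$, and $\sum_j\lambda'^2\|D_\theta b_j'\|^2\leq Cm^{-0.05}$. Finally, \eqref{position} and \eqref{zbound} give
\[
\sum_j\|(r-k'T')b_j'\|^2\leq C\eps^2T^2+m^C(T'/N)^2\leq Cm^{-4}(\eps'T')^2,
\]
and $N'/(\eps'T')=\negl$. Thus $\sum_{j\in\mathcal G}[b_j']^2\leq Cm^{-0.05}$. Lemma \ref{round}, applied on each $O_j$, yields packets of resolution $N'$ and total mass at most $\|g\|^2$. The errors have disjoint supports.

It remains to treat $b_0$. Since $g_0$ is bounded, removing the sets $O_j$ from $b_0$ costs $Cm^{-0.01}$. On the other cubes apply Lemma \ref{round} to $\mathcal T_{T'}b_0$, with the old $k,\ell$ and with resolution $N/m$. The same estimates give $[\mathcal T_{T'}b_0]\leq C/m$. These packets have total mass at most $\|g_0\|^2\leq10^{-4}$.
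\end{proof}

\section{Proof of Theorem \ref{main}}

We first show that a Coulomb potential placed arbitrarily far away can change a spectral measure by a definite amount.

\begin{theorem}\label{key}
There are $A_0,c_0>0$ and a compact interval $I_0\subset(0,\infty)$, with $\frac12$ in its interior, such that the following holds. Let $H_0=-\frac12\Delta+V_0$ with $V_0\in C_c^\infty$. Let $\psi$ be a real unit vector with $\mu_\psi^{H_0}$ supported in $I_0$, and let $R>0$. Then there is $V\in C_c^\infty(\{|x|>R\})$ with $|V|\leq A_0/|x|$ and
\[
\|\mu_\psi^{H_0+V}-\mu_\psi^{H_0}\|\geq c_0.
\]
\end{theorem}

\begin{proof}
Let $\eps_0$ be small, depending only on $d$. Put $I_0=\{k^2/2:|k-1|\leq\eps_0^5\}$ and $N_0=\eps_0^{-4}$. The initial time $T_0$ will be large, depending on all the data.

\emph{Step 1: the first packets.} Take $\psi_+$ from Lemma \ref{scat}. Finitely many rotations of the cone $\{|\phi|<\frac12,\ \theta\in(0,1)^p\}$ cover $\R^d\setminus\{0\}$. So, after a rotation, there is a unit vector $\varphi$ with $|\langle\varphi,\psi_+\rangle|\geq4c_1$, where $c_1>0$ depends only on $d$, such that $\hat\varphi$ is smooth and compactly supported in this cone and in $\{|\xi|^2/2\in I_0\}$.

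By \eqref{free}, $e^{iT_0\Delta/2}\varphi=e^{ir}b+o(1)$, where up to a constant phase
\[
b=T_0^{-1/2}e^{i(r-T_0)^2/2T_0}\,G(r/T_0,\phi,\theta)
\]
with a fixed smooth $G$. At scale $(T_0,\eps_0)$, with $k=1$, $\ell=0$ and $N=N_0$, we have $[b]\leq C\eps_0+o(1)$. Let $\psi_0$ be the sum of packets given by Lemma \ref{round}. Its total mass is at most $1$.

If $V$ is supported in $|x|\geq2T_0$, $|V|\leq A_1/|x|$ and $H=H_0+V$, then
\[
\|e^{-iT_0H}\psi-e^{-iT_0H_0}\psi\|\leq\frac{A_1}{2T_0}\int_0^{T_0}\|1_{|x|\geq2T_0}e^{-i\tau H_0}\psi\|\,d\tau.
\]
The right side tends to zero as $T_0\to\infty$, by Lemma \ref{scat}. So for large $T_0$ and all such $V$,
\begin{equation}\label{overlap}
|\langle\psi_0,e^{-iT_0H}\psi\rangle|\geq3c_1.
\end{equation}

\emph{Step 2: the scales.} Assume that $T_0\geq N_0^2$. Define
\[
\eps_i=\min(N_i,T_i/N_i)^{-1/4},\qquad T_{i+1}=m_i^{4.1}T_i,\qquad N_{i+1}=m_i^{4.2}N_i,
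\]
where $\log m_i=L_i^{3/4}$ and $L_i=\log\eps_i^{-1}$. The ratio $T_i/N_i$ decreases by the factor $m_i^{0.1}$ at each step. Stop at the first index $n$ with $T_n/N_n<N_0$. Then $L_i\geq L_0/2$ for all $i\leq n$, and $L_n\leq L_0$. The sequence $L_i$ first increases and then decreases, in steps comparable to $L_i^{3/4}$, with at most one exceptional step. Hence each interval $[L,2L]$ contains at most $CL^{1/4}$ of its terms. Consequently
\begin{equation}\label{sum}
\sum_{i\leq n}\Big((\log m_i)^{-1/2}+e^{-L_i^{1/8}/2}+\eps_i\Big)\leq CL_0^{-1/8}.
\end{equation}

\emph{Step 3: iteration.} We construct sums $\psi_i$ of packets at scale $(T_i,\eps_i)$, in distinct cubes, of total mass at most $1$. The \emph{lag} of a packet of resolution $N$ is
\[
x=\log(N_i/N)/\log m_i.
\]
All packets of $\psi_i$ will have $0\leq x\leq L_i^{1/8}$. This gives $\eps_iN_i\leq N\leq N_i$, and so \eqref{range} holds.

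Apply Lemma \ref{step} to each packet of $\psi_i$, with $N'=\min(m_i^{4.25}N,N_{i+1})$. By \eqref{sum}, all wave numbers stay within $0.05$ of $1$. Note that $\log m_i/\log m_{i+1}=1+O(L_i^{-1/4})$. So a new packet of resolution $N'$ has lag at most $\max(x-0.05,0)+0.01$, and one of resolution $N/m_i$ has lag at most $x+5.21$. Let $\Sigma_i$ be the sum of $e^x$ times the mass, over the packets at stage $i$. Then
\[
\Sigma_{i+1}\leq\big(e^{-0.04}+10^{-4}e^{5.21}\big)\Sigma_i+2\leq0.99\,\Sigma_i+2,
\]
and hence $\Sigma_i\leq200$. Discard the new packets of lag greater than $L_{i+1}^{1/8}$. Their total mass is at most $200e^{-L_{i+1}^{1/8}}$. The others form $\psi_{i+1}$.

Let $V$ be the sum of all the potentials used, and put $H=H_0+V$. The supports of these potentials are disjoint, so $|V|\leq A_1/|x|$. Each function $\Psi$ from Lemma \ref{step} meets only its own potential, and it does not meet $V_0$ when $T_0$ is large. Within one stage, the errors of different packets lie over disjoint cubes and are therefore orthogonal. Duhamel's formula and \eqref{sum} give
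\[
\|e^{-i(T_n-T_0)H}\psi_0-\psi_n\|\leq CL_0^{-1/8}.
\]
For small $\eps_0$, \eqref{overlap} now yields $|\langle\psi_n,e^{-iT_nH}\psi\rangle|\geq2c_1$.

\emph{Step 4: reflection.} In each packet of $\psi_n$, replace $1_Q$ by the smooth function $\chi_{m_n}(\vt)$. This changes $\psi_n$ by $O(m_n^{-1/8})$, which is less than $c_1$. The resulting functions $\psi^Q$ have disjoint supports in $0.7T_n\leq|x|\leq1.4T_n$, where $V_0+V=0$. Their resolutions satisfy $N\geq\eps_nN_n\geq\eps_0^5T_n$. By \eqref{packet} and \eqref{conj},
\[
\|(H-k^2/2)\psi^Q\|\leq C(\eps_0)\,T_n^{-1}\|a\|,
\]
where $k$ and $a$ are the data of the packet. So Lemma \ref{reflect} applies with $K$ depending only on $d$. It gives $W$ such that $\mu_\psi^{H+W}$ and $\mu_\psi^H$ are at distance at least $c(K)$. One of them is at distance at least $c(K)/2$ from $\mu_\psi^{H_0}$.

Both $V$ and $V+W$ are bounded by $(A_1+2)/|x|$, and they are supported in $|x|>R+1$ when $T_0$ is large. Finally we mollify the one we have chosen. The spectral measures then converge weakly, and total variation is lower semicontinuous. The theorem follows with $c_0=c(K)/4$ and $A_0=A_1+3$.
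\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Convergence in $X_\Gamma$ implies uniform convergence, and compactly supported potentials are dense. By Lemmas \ref{scat} and \ref{wonder}, a generic $V\in X_\Gamma$ has no positive eigenvalue.

Let $0<k<A/A_0$ and $I=k^2I_0$. By scaling, Theorem \ref{key} holds for $I$ with the bound $|V|\leq kA_0/|x|$. This bound is smaller than $\Gamma(x)$ for large $|x|$. Fix a real $\varphi\in L^2$, write $\mu_V$ for its spectral measure, and put
\begin{equation}\label{var}
\mathcal S(V)=\int_I\sqrt{\mu_V'}\,dE=\inf_\chi\frac12\Big(\int_I\chi^2\,d\mu_V+\int_I\chi^{-2}\,dE\Big).
\end{equation}
The infimum is over positive continuous functions on $I$. This formula shows that $\mathcal S$ is upper semicontinuous. We claim that, for every compactly supported $V_0\in X_\Gamma$ and every $R$, there is $V\in C_c^\infty(\{|x|>R\})$ with $V_0+V\in X_\Gamma$ and
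\begin{equation}\label{contract}
\mathcal S(V_0+V)\leq(1-c_0^2/10)\,\mathcal S(V_0).
\end{equation}

We may assume that $\mathcal S_0=\mathcal S(V_0)>0$. Given $\delta>0$, use \eqref{var} to choose $\chi$ with
\[
\big\|\chi\sqrt{\mu_{V_0}'}-\chi^{-1}\big\|_{L^2(I)}\leq\delta,
\]
and extend it by zero. Put $H_0=-\frac12\Delta+V_0$ and $\psi=\chi(H_0)\varphi$. This vector is real. Its spectral measure $\sigma_0=\chi^2\mu_{V_0}$ is absolutely continuous and has mass $\mathcal S_0+O(\delta)$. Apply Theorem \ref{key} to $\psi/\|\psi\|$, and put $H=H_0+V$ and $\sigma=\chi^2\mu_{V_0+V}$.

As $R\to\infty$ we have $\|V\|_\infty\to0$. Since the endpoints of $I$ are not eigenvalues of $H_0$, it follows that $\chi(H)\varphi\to\psi$. Thus, for large $R$, we have $V_0+V\in X_\Gamma$ and $\|\sigma-\mu_\psi^H\|\leq\delta$. So $\|\sigma\|=\mathcal S_0+O(\delta)$ and $\|\sigma-\sigma_0\|\geq c_0\mathcal S_0-O(\delta)$. The Cauchy--Schwarz inequality gives
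\[
\|\sigma-\sigma_0\|^2\leq(\|\sigma\|+\|\sigma_0\|)^2-4\Big(\int_I\sqrt{\sigma'\sigma_0'}\Big)^2.
\]
Therefore
\[
\mathcal S(V_0+V)=\int_I\sqrt{\sigma'}\,\chi^{-1}\leq\int_I\sqrt{\sigma'\sigma_0'}+O(\delta)\leq\sqrt{1-c_0^2/4}\;\mathcal S_0+O(\delta).
\]
Taking $\delta$ small proves \eqref{contract}.

Iterating \eqref{contract}, we can make $\mathcal S$ as small as we like without changing $V_0$ on a prescribed ball. So the open sets $\{\mathcal S<1/n\}$ are dense, and $\mathcal S=0$ on a dense $G_\delta$. Now let $\varphi$ run over a countable dense set of real functions. Let $I$ run over countably many intervals of the above form that cover $(0,A^2/(2A_0^2))$. By Baire's theorem, a generic $V\in X_\Gamma$ has neither eigenvalues nor absolutely continuous spectrum in this interval. Since $-\Delta+V=2(-\frac12\Delta+\frac12V)$, the theorem holds with $c_d=(2A_0)^{-2}$.
\end{proof}

\end{document}
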